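\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}

\begin{document}

\title{Generic gradient growth for the 2D Euler equation without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega^*$ be a steady state of the 2D Euler equation on $\TT^2$ which is orbitally stable up to a translation and has a saddle point. Jeong, Yao and Zhou found an open set of data near $\omega^*$ whose vorticity gradient grows superlinearly. We show that such growth is the rule in a whole neighborhood of $\omega^*$: it occurs on a set that is open and dense in $L^\infty$, and on a residual set in $H^s$ for $2<s<3$. For a residual set of data in $C^\infty$, we prove that the gradient exceeds any prescribed rate $o(t)$. This uses a counting argument which produces smooth perturbations that are transported almost passively. In the plane, superlinear growth holds for an open and dense set of smooth data in the stability class of the Lamb dipole.
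\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of solutions to
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
on $\TT^2=[-\pi,\pi)^2$, where the vorticity has mean zero, and on $\RR^2$. We say that a solution \emph{grows superlinearly} if
\begin{equation}\label{super}
\int_0^\infty\nrm{\nabla\omega(t)}_{L^\infty}^{-1}\,dt<\infty .
\end{equation}
This property implies
\begin{equation}\label{tlogt}
\limsup_{t\to\infty}\frac{\nrm{\nabla\omega(t)}_{L^\infty}}{t\log t}=\infty .
\end{equation}
Our subject is the size of the set of initial data that produce growth.

\subsection{Previous works on gradient growth}

Solutions with $C^1$ data are global, and their gradient obeys a double exponential upper bound \cite{MB,Yud}. This bound is attained in the disc \cite{KS}. Without a boundary, the results closest to ours are the following; see \cite{DE} for a survey.

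\begin{itemize}[leftmargin=\parindent]
\item Denisov \cite{Den} obtained superlinear growth for smooth symmetric data on $\TT^2$, from the flux of the velocity through a small box around a saddle point. Zlato\v{s} \cite{Z} obtained exponential growth for symmetric $C^{1,\alpha}$ data.

\item Choi and Jeong \cite{CJ} proved linear growth near the Lamb dipole. Jeong, Yao and Zhou \cite{JYZ} placed Denisov's box in a slowly moving frame. They proved \eqref{super} on $\TT^2$ for an open set of data without symmetry, and on $\RR^2$ for certain smooth compactly supported data. In both cases the data carry two thin stripes of vorticity, of amplitude one, across the box.

\item Yudovich conjectured that gradient growth is typical; see \cite{MSY}. Koch \cite{Koch} showed how to convert stretching by the flow into growth of the vorticity, and \cite[Section 3]{DE} contains generic growth results in H\"older spaces near stable steady states. Alazard and Said \cite{AS} proved that the norm of the solution is unbounded for generic data in each of the spaces $W^{1,p}(\TT^2)$, $p>2$, $C^1(\TT^2)$ and $H^s$, $s>1$. Their theorems give no rate, and the norm that grows is the one that defines the topology.

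\item For vorticity in $\RR^2$ that is odd in $x_2$ and nonnegative for $x_2>0$, Chen and Sun \cite{CS} proved linear growth for a dense set of data. Chen and Zhang \cite{CZ} placed infinitely many components far apart in $\RR^2$. They reached any rate $e^{o(t)}$ with finite energy, and a double exponential rate with infinite energy. Their data do not have compact support.
\end{itemize}

Two questions remain open after these works.
\begin{enumerate}[label=(\alph*)]
\item Is superlinear growth typical near a stable steady state with a saddle point, or does it require specially prepared data?
\item Does the gradient itself grow for generic \emph{smooth} data on $\TT^2$? Here only perturbations that are small in every $C^k$ are allowed, so the high frequency perturbations of \cite{Koch,AS} are not available.
\end{enumerate}

\subsection{Generic small scale formation on $\TT^2$}

Let $C_0^1(\TT^2)$ be the space of $C^1$ functions with mean zero. We use the notions of \cite{JYZ}.

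\begin{definition}\label{def}
A steady state $\omega^*\in C_0^1(\TT^2)$ is \emph{orbitally stable up to a translation} if for each $\ep>0$ there is $\delta>0$ such that $\omega_0\in C^1_0(\TT^2)$ and $\nrm{\omega_0-\omega^*}_{L^2}<\delta$ imply
\[
\inf_{z\in\TT^2}\nrm{\omega(t)-\omega^*(\cdot-z)}_{L^2}<\ep\quad\text{for all }t\ge0 .
\]
A \emph{saddle point} of $\omega^*$ is a critical point of $\Delta^{-1}\omega^*$ at which the Hessian has negative determinant.
\end{definition}

Our first result answers question (a).

\begin{theorem}[Superlinear growth is generic]\label{thm1}
Let $\omega^*\in C_0^1(\TT^2)$ be a steady state which is orbitally stable up to a translation and has a saddle point, and let $M>\nrm{\omega^*}_{L^\infty}$. There is $\delta>0$ such that the set
\[
\cU:=\big\{\omega_0\in C_0^1(\TT^2):\ \nrm{\omega_0}_{L^\infty}<M,\ \nrm{\omega_0-\omega^*}_{L^2}<\delta\big\}
\]
has the following properties.
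\begin{enumerate}[label=\textup{(\alph*)}]
\item The bound \eqref{super} holds on a subset of $\cU$ which is open and dense for the $L^\infty$ norm.
\item For $2<s<3$, \eqref{super} holds on a dense subset, and \eqref{tlogt} on a residual subset, of $\cU\cap H^s$ in the $H^s$ topology.
\end{enumerate}
\end{theorem}

Part (a) replaces the open set of \cite[Theorem 1.3]{JYZ} by an open and dense one, in the same topology. It also drops the assumption that $\omega^*$ has no smaller period. The value of the integral in \eqref{super} now depends on the datum. Some exceptional set is unavoidable, since $\omega^*\in\cU$.

Our second result answers question (b) in the same neighborhood.

\begin{theorem}[Generic growth for smooth data]\label{thm2}
Let $\cU$ be as in Theorem~\ref{thm1}, and let $\gamma:[0,\infty)\to(0,\infty)$ satisfy $\gamma(t)/t\to0$. Then
\[
\limsup_{t\to\infty}\frac{\nrm{\nabla\omega(t)}_{L^\infty}}{\gamma(t)}=\infty
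\]
for a residual set of data in $\cU\cap C^\infty$, in the $C^\infty$ topology.
\end{theorem}

To our knowledge, even the unboundedness of the gradient was not known for a residual subset of an open set of $C^\infty(\TT^2)$ containing a steady state.

The states $\alpha\cos x_1+\beta\cos x_2$ with $\alpha,\beta>0$ satisfy the hypotheses of both theorems \cite{WZ}. For them, the superlinear rate can also be reached by perturbations that are small in every norm.

\begin{proposition}\label{prop_cos}
Let $\alpha,\beta>0$. Every $C^\infty$ neighborhood of $\omega^*=\alpha\cos x_1+\beta\cos x_2$ contains a smooth mean-zero $\tilde\omega_0$ such that \eqref{super} holds for all $\omega_0\in C_0^1(\TT^2)$ close enough to $\tilde\omega_0$ in $L^\infty$.
\end{proposition}

The moving frame and the flux argument in our proofs are those of \cite{JYZ} and \cite{Den}. We add two ingredients. The first is a bound on how fast the exit time from the box can vary along a level curve of the vorticity. It shows that, if the gradient grows slowly, there is a time window in which only particles from a tiny set can leave the box (Proposition~\ref{window}).

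The second is a counting argument. If the gradient is polynomially bounded up to time $T$, the velocity is determined, up to a small error, by its values at polynomially many points. This is an inviscid, finite time version of the determining nodes of Foias and Temam \cite{FT}. A ball in $C^k$ contains so many separated data that two of them must have almost the same velocity. Their difference is then transported almost passively. The flux argument, applied to this difference, makes too much fluid leave the box during the window.

\begin{remark}[What is not proved]
We expect \eqref{tlogt} to be generic in $C^\infty$, and Theorem~\ref{thm2} stops just short of this. The loss comes from the logarithmic divergence of the period of level curves near a nondegenerate saddle of $\omega_0$. Such saddles can be removed by small perturbations in $H^s$ for $s<3$, but not in $C^2$. We also obtain no rate faster than \eqref{super}. In particular, we do not settle whether exponential growth is possible for smooth data on $\TT^2$.
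\end{remark}

\subsection{Generic small scale formation on $\RR^2$}

Let $\omega_L$ be the Lamb dipole which is supported in the unit disc and travels to the right with unit speed. Let $\cX_{odd,+}$ be the class of bounded functions with $(1+|x|)\omega\in L^1$ that are odd in $x_2$ and nonnegative for $x_2>0$. Put $\nrm{\omega}_{\cX}=\nrm{x_2\omega}_{L^1}+\nrm{\omega}_{L^2}$. The dipole is orbitally stable in this class \cite{AC}. Here the sign condition makes genericity much easier, and no rate is lost in the smooth topology.

\begin{theorem}\label{thm3}
There are $\delta,C>0$ with the following property. Let $\omega_0\in C_c^1(\RR^2)\cap\cX_{odd,+}$ satisfy
\begin{equation}\label{lambclass}
|\operatorname{supp}\omega_0|<5,\qquad \nrm{\omega_0}_{L^\infty}<\nrm{\omega_L}_{L^\infty}+3,\qquad\nrm{\omega_0-\omega_L}_{\cX}<\delta .
\end{equation}
If $\partial_2\omega_0>0$ on the segment $[-\frac65,-\frac45]\times\{0\}$, then
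\[
\int_0^\infty\nrm{\nabla\omega(t)}_{L^\infty}^{-1}\,dt\le C\int_{-6/5}^{-4/5}\frac{dx_1}{\partial_2\omega_0(x_1,0)} .
\]
Consequently, among the data in $C_c^\infty\cap\cX_{odd,+}$ satisfying \eqref{lambclass}, the bound \eqref{super} holds on a set which is open in $C^1$ and dense in $C_c^\infty$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec_torus} treats the torus and Section~\ref{sec_plane} the plane. Appendix~\ref{app} contains the version of Denisov's flux argument that we need.

\subsection{Notations}
We write $|E|$ for the length or area of a set $E$. For a $C^1$ function $g$ and a subset $J$ of a level set of $g$, we put
\[
\cL(J):=\int_J\frac{d\ell}{|\nabla g|} .
\]
If $J$ is an arc without critical points, this is the time that the flow of $\nabla^\perp g$ needs to traverse it. A \emph{regular level curve} is a component of a level set that contains no critical point. On $\TT^2$ it is a simple closed curve, and we call $\cL(J)$ its \emph{period}. Finally, $E_P(g)$ is the set of points which do not lie on a regular level curve of period at most $P$.

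\section{Generic growth on the torus}\label{sec_torus}

Throughout this section, $\omega^*$ and $M$ are as in Theorem~\ref{thm1}, and $u^*$ is the velocity of $\omega^*$.

\subsection{The moving frame}

At the saddle point, $Du^*$ has eigenvalues $\pm\lambda$ with $\lambda>0$. Choose affine coordinates $y=(y_1,y_2)$ of determinant one, centered at the saddle point and directed along the eigenvectors. Fix $r>0$ so small that $[-2r,2r]^2$ embeds in $\TT^2$ and
\begin{equation}\label{linear}
|u^*(y)-(\lambda y_1,-\lambda y_2)|\le\tfrac\lambda4|y|\quad\text{on }D:=[-r,r]^2 .
\end{equation}
Put $c_0=\lambda r/4$. Gradients in the coordinates $x$ and $y$ differ by at most a fixed factor $C_*$.

The next lemma is essentially contained in \cite[Section 2]{JYZ}. We include a proof because we allow $\omega^*$ to have smaller periods, and because we need continuity in the data.

\begin{lemma}\label{frame}
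If $\delta$ is small, then for every $\omega_0\in\cU$ there is $p\in C^1([0,\infty);\RR^2)$ with $p(0)=0$ and the following property. The function $\rho(t)=\omega(t,\cdot+p(t))$ is transported by $v(t)=u(t,\cdot+p(t))-\dot p(t)$, and for all $t\ge0$,
\begin{equation}\label{box}
\pm v_1\ge c_0\ \text{ on }D\cap\{y_1=\pm r\},\qquad \mp v_2\ge c_0\ \text{ on }D\cap\{y_2=\pm r\}.
\end{equation}
If a sequence in $\cU$ converges in $L^2$ to an element of $\cU$, then on bounded time intervals $v$ and its flow converge uniformly, and $\omega(t)$ converges in $L^2$.
\end{lemma}

\begin{proof}
There are linearly independent $\xi^1,\xi^2\in\ZZ^2$ with $\hat\omega^*(\xi^j)\ne0$. Otherwise $\Delta^{-1}\omega^*$ would depend on a single linear form, and its Hessian would be degenerate everywhere.

Given a small $\ep$, take $\delta\le\ep$ from Definition~\ref{def}, and choose $z(t)$ with $\nrm{\omega(t)-\omega^*(\cdot-z(t))}_{L^2}<\ep$. Then $|\hat\omega(t,\xi^j)|\ge\frac12|\hat\omega^*(\xi^j)|$. Using continuous branches of the argument, define $p$ by
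\[
\xi^j\cdot p(t)=\arg\hat\omega(0,\xi^j)-\arg\hat\omega(t,\xi^j),\qquad j=1,2.
\]
For any solution,
\begin{equation}\label{quad}
\frac d{dt}\hat\omega(t,\xi)=-i\int_{\TT^2}e^{-i\xi\cdot x}\,(\xi\cdot u)\,\omega\,dx .
\end{equation}
The right side is a bounded quadratic form in $\omega\in L^2$ that vanishes on steady states, in particular on translates of $\omega^*$. Hence $|\dot p|\le C\ep$.

Comparing phases gives $\xi^j\cdot(p-z)=O(\ep)$ modulo $2\pi$. So $p(t)-z(t)$ is within $C\ep$ of the finite set $S=\{s\in\TT^2:\xi^1\cdot s,\ \xi^2\cdot s\in2\pi\ZZ\}$. Therefore the continuous function $h(t)=\nrm{\rho(t)-\omega^*}_{L^2}$ stays within $C\ep$ of the finite set $\{\nrm{\omega^*(\cdot+s)-\omega^*}_{L^2}:s\in S\}$. Since $h(0)<\ep$, it follows for small $\ep$ that $h\le C\ep$ at all times. Thus
\[
\nrm{v-u^*}_{L^\infty}\le C\nrm{\rho-\omega^*}_{L^4}+C|\dot p|\le C(M\ep)^{1/2}+C\ep\le c_0
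\]
for small $\ep$. Together with \eqref{linear}, this gives \eqref{box}.

For data bounded in $L^\infty$ and converging in $L^2$, Yudovich's stability theorem \cite{MB,Yud} gives uniform convergence of $u$ and $L^2$ convergence of $\omega$ on bounded time intervals. By \eqref{quad}, $p$ converges in $C^1$. So $v$ converges uniformly, and so does its flow, because the limiting field is Lipschitz.
\end{proof}

We fix such a $\delta$, with $\delta<\nrm{\omega^*}_{L^2}$, so that $0\notin\cU$.

\subsection{Exit times and level curves}\label{sec_exit}

Here $v$ is any continuous divergence-free field, $C^1$ in space, that satisfies \eqref{box}, and $\rho$ is a $C^1$ function transported by $v$. Let $G$ be a continuous positive function with $G(t)\ge\nrm{\nabla_y\rho(t)}_{L^\infty}$, and put
\[
\Lambda(t):=\int_0^t\frac{c_0}{G(s)}\,ds,\qquad t\in[0,\infty].
\]

Let $X(t,s,y)$ be the position at time $t$ of the particle that is at $y$ at time $s$. For $y\in D$, the \emph{exit time} $\tau_s(y)\in[s,\infty]$ is the first time $t\ge s$ at which this particle meets a vertical side of $D$. The \emph{entry time} $\sigma_s(y)$ is the last time in $[0,s]$ at which it meets a horizontal side, or $0$ if there is none.

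By \eqref{box}, the particle stays in $D$ between these times, and it crosses the sides transversally. This has the following consequences.
\begin{itemize}[leftmargin=\parindent]
\item The functions $\tau_s$ and $\sigma_s$ are continuous on $D$. By the implicit function theorem, $\tau_s$ is $C^1$ with nonzero gradient where it is finite, and $\sigma_s$ is $C^1$ where it is positive.
\item The sets $L_s$ and $R_s$ of points that exit through the left and the right side are disjoint and open in $D$. Their union is $\{\tau_s<\infty\}$. So any connected subset of $D$ that meets both of them contains a point with $\tau_s=\infty$.
\item Let $E$ be a measurable set of pairs (time, point on a fixed side of $D$). If the particles that cross the side at these pairs are distinct, they fill an area
\begin{equation}\label{flux}
\int_E|v\cdot n|\,dt\,d\ell\ge c_0|E|.
\end{equation}
\end{itemize}

\begin{lemma}\label{lip}
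Let $J\subset D$ be an arc of a level set of $\rho(s)$ without critical points. For all $y,y'\in J$,
\[
\Lambda(\tau_s(y))\le\Lambda(\tau_s(y'))+\cL(J),\qquad\Lambda(\sigma_s(y))\le\Lambda(\sigma_s(y'))+\cL(J).
\]
Moreover, $\cL$ is preserved by the flow.
\end{lemma}

\begin{proof}
Parametrize $J$ by $\dot y(\theta)=\nabla^\perp\rho(s,y(\theta))$ on an interval of length $\cL(J)$. The flow preserves area and transports $\rho$, so
\[
\partial_\theta X(t,s,y(\theta))=\nabla^\perp\rho\big(t,X(t,s,y(\theta))\big).
\]
This proves the last assertion. Where $\tau(\theta)=\tau_s(y(\theta))$ is finite, differentiate the identity $X_1(\tau(\theta),s,y(\theta))=\pm r$. We get $v_1\,\tau'(\theta)=\partial_2\rho$, with $v_1$ and $\partial_2\rho$ evaluated at the time and place of exit. Hence $|\tau'|\le G(\tau)/c_0$, that is, $|(\Lambda\circ\tau)'|\le1$. Since $\Lambda\circ\tau$ is continuous with values in $[0,\infty]$, and is constant on $\{\tau=\infty\}$, the first inequality follows. The same computation on $\{\sigma_s>0\}$ gives the second.
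\end{proof}

A closed level curve may remain inside $D$ for a long time. The next lemma shows that it must leave together with the fluid it encloses.

\begin{lemma}\label{maxp}
Let $J$ be a Jordan curve in the interior of $D$, and let $e$ be a point enclosed by it. Then $\min_J\tau_s\le\tau_s(e)\le\max_J\tau_s$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the closed disc bounded by $J$. Since $\tau_s$ has no critical point where it is finite, its minimum over $\Delta$ is attained on $J$.

Suppose that $\max_J\tau_s<t<\tau_s(e)$. The compact set $W=\{y\in\Delta:\tau_s(y)\ge t\}$ is disjoint from $J$, so $\tau_s=t$ on $\partial W$. Thus $X(t,s,W)$ is a compact subset of $D$ whose boundary lies in the vertical sides. It contains $X(t,s,e)$, which is not on a vertical side. Moving vertically from this point, we reach a boundary point that is not on a vertical side, a contradiction.
\end{proof}

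\begin{proposition}\label{window}
Suppose that $\rho(0)\in C^1(\TT^2)$ has $n<\infty$ critical points. Let $P>0$ and $T<\infty$ satisfy $\Lambda(T)\ge(3n+4)P$. Then there is an open interval $I\subset(0,T)$ such that
\[
\int_I\frac{c_0}{G}\,dt=P\qquad\text{and}\qquad\{y\in D:\tau_0(y)\in I\}\subset E_P(\rho(0)).
\]
\end{proposition}

\begin{proof}
Define $s$ by $\Lambda(s)=2P$. Let $y\in D\setminus E_P(\rho(0))$ satisfy $\Lambda(\tau_0(y))>3P$, and put $z=X(s,0,y)$. Then $z\in D$, $\sigma_s(z)=0$ and $\tau_s(z)=\tau_0(y)$. The level curve $J$ of $\rho(s)$ through $z$ is regular and has period at most $P$.

We claim that $J$ does not meet $\partial D$. Otherwise, follow $J$ from $z$ to the first point $z'\in\partial D$, and apply Lemma~\ref{lip} to this arc. If $z'$ is on a vertical side, then $\tau_s(z')=s$, and we get $\Lambda(\tau_0(y))\le3P$. If $z'$ is on a horizontal side, then $\sigma_s(z')=s$, and we get $2P\le P$. Both are false.

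So $J$ bounds a disc in $D$, and this disc contains a critical point $e$ of $\rho(s)$. By Lemmas~\ref{lip} and \ref{maxp}, $\Lambda(\tau_0(y))$ is within $P$ of $\Lambda(\tau_s(e))$. There are at most $n$ possible points $e$. Thus all finite values $\Lambda(\tau_0(y))>3P$ with $y\notin E_P(\rho(0))$ lie in $n$ closed intervals of length $2P$.

The complement of these intervals in $(3P,(3n+4)P)$ has length at least $(n+1)P$ and at most $n+1$ components. So it contains an open interval of length $P$. We let $I$ be its preimage under $\Lambda$.
\end{proof}

\subsection{Proof of generic superlinear growth}

In this subsection $G(t)=\nrm{\nabla_y\rho(t)}_{L^\infty}$, so \eqref{super} means that $\Lambda(\infty)<\infty$.

\begin{proof}[Proof of Theorem~\ref{thm1}(a)]
Let $\omega_0\in\cU$ violate \eqref{super}, and let $\eta>0$ be small. We will find, within $L^\infty$ distance $2\eta$ of $\omega_0$, a ball of data that all satisfy \eqref{super}. This shows that the set where \eqref{super} fails is nowhere dense.

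\smallskip\noindent\textbf{Step 1. A short bridge between the two exits.}
Let $S_t$ be the set of points on the top side of $D$ with $\tau_t=\infty$. Particles that enter at such points never leave $D$, so they are distinct. By \eqref{flux},
\[
c_0\int_0^\infty|S_t|\,dt\le|D| .
\]
Since $\int_0^\infty G^{-1}dt=\infty$, there is $t_0$ with $G(t_0)|S_{t_0}|<\eta$.

Let $\ell=\sup\{y_1:(y_1,r)\in L_{t_0}\}$ and $\ell'=\inf\{y_1>\ell:(y_1,r)\in R_{t_0}\}$. Then $[\ell,\ell']\times\{r\}\subset S_{t_0}$, so $G(t_0)(\ell'-\ell)<\eta$. The sets $L_{t_0}$ and $R_{t_0}$ are open. Hence, just below the top side, there is a closed rectangle $Q$ in the interior of $D$ whose left side lies in $L_{t_0}$, whose right side lies in $R_{t_0}$, and on which $\rho(t_0)$ has oscillation less than $\eta$. Put $Q_0=X(0,t_0,Q)$. The oscillation of $\omega_0$ on $Q_0$ is less than $\eta$.

\smallskip\noindent\textbf{Step 2. The bridge persists.}
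We mark the objects associated with another datum $\tilde\omega_0\in\cU$ by a tilde. The left and right sides of $Q$ are compact, and they exit transversally in finite time. By Lemma~\ref{frame}, there is therefore $d>0$ with the following property. If $\nrm{\tilde\omega_0-\omega_0}_{L^2}<d$, then $\tilde Q=\tilde X(t_0,0,Q_0)$ lies in $D$, its left side lies in $\tilde L_{t_0}$, and its right side lies in $\tilde R_{t_0}$.

\smallskip\noindent\textbf{Step 3. The perturbation.}
Choose a smooth $f$ with $|f|\le\eta$, equal to $\eta$ on the top side of $Q_0$ and to $-\eta$ on its bottom side. Take its support so small in area that $\nrm f_{L^2}<d/2$ and that its mean $\bar f$ satisfies $|\bar f|<\eta/2$.

Let $\tilde\omega_0\in C^1_0$ be close enough to $\omega_0+f-\bar f$ in $L^\infty$. Then $\tilde\omega_0\in\cU$ and Step 2 applies. Moreover, the values of $\tilde\omega_0$ on the top side of $Q_0$ exceed those on the bottom side by at least $\eta/2$. Lemma~\ref{fluxlemma}, applied to $\tilde Q$ and $\tilde\rho$, gives a finite $t_1$ with
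\[
\frac\eta2\int_{t_1}^\infty\frac{c_0}{\tilde G}\,dt\le|D| .
\]
So $\tilde\omega_0$ satisfies \eqref{super}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(b)]
\textbf{Step 1. Bounded periods imply growth.}
Suppose that $\omega_0\in\cU$ has $n<\infty$ critical points, and that all its regular level curves have period at most $P$. Then $E_P(\omega_0)$ lies in finitely many level sets, and has measure zero. On the other hand, $\tau_0$ is continuous on $D$ and takes the values $0$ and $\infty$. So $\{\tau_0\in I\}$ has positive measure for every nonempty open interval $I\subset(0,\infty)$. Proposition~\ref{window} now forces $\Lambda(\infty)\le(3n+4)P$.

\smallskip\noindent\textbf{Step 2. Such data are dense.}
It suffices to approximate a smooth Morse function $g\in\cU$. Near each of its saddles, choose smooth coordinates $z$ in which $g=c+z_1z_2$. Let $\chi$ be a cutoff supported in this chart and equal to $1$ near $0$. Replace $g$ in the chart by
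\[
g_\ep=c+z_1z_2\,|z|^{-\ep\chi(z)} .
\]
The third derivatives of $g_\ep-g$ are bounded by $C\ep|z|^{-1-\ep}(1+|\log|z||)$, and the lower derivatives are less singular. So $g_\ep\to g$ in $W^{3,q}$ for every $q<2$, and hence in $H^s$ for $s<3$.

For small $\ep$ no critical point is created. Indeed, $z\cdot\nabla g_\ep=(2+O(\ep))(g_\ep-c)$, and $\nabla g_\ep\ne0$ on the punctured axes.

Near $z=0$, the function $g_\ep-c$ is homogeneous of degree $2-\ep$. So every level set meets the annulus $|z|\sim2^{-j}$ in length at most $C2^{-j}$, and $|\nabla g_\ep|\ge C^{-1}2^{-j(1-\ep)}$ there. The contribution of the chart to $\cL$ is thus at most $C\sum_j2^{-j\ep}<\infty$, uniformly in the level. The contributions from nondegenerate extrema, and from the region where the gradient is bounded below, are also uniformly bounded. After subtracting its mean, $g_\ep$ satisfies the hypotheses of Step 1.

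\smallskip\noindent\textbf{Step 3. Baire's theorem.}
By Lemma~\ref{frame}, $\nrm{\nabla\omega(t)}_{L^\infty}$ is a lower semicontinuous function of the datum for each fixed $t$. So for each integer $j\ge 2$ the set
\[
\{\omega_0\in\cU\cap H^s:\ \nrm{\nabla\omega(t)}_{L^\infty}>j\,t\log t\ \text{ for some }t>j\}
\]
is open. It contains every datum satisfying \eqref{super}, so it is dense. On the intersection of these sets, \eqref{tlogt} holds.
\end{proof}

\subsection{The counting argument}

Theorem~\ref{thm2} follows from the next proposition.

\begin{proposition}\label{count}
Let $g\in\cU$ be a smooth Morse function, and let $k\ge2$ be an integer. There is $\kappa=\kappa(g,k)\in(0,1]$ with the following property. For all $\ep,t_*>0$, there are $\omega_0\in\cU\cap C^\infty$ and $t\ge t_*$ such that
\[
\nrm{\omega_0-g}_{C^k}<\ep\qquad\text{and}\qquad\nrm{\nabla\omega(t)}_{L^\infty}>\kappa t .
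\]
\end{proposition}

\begin{proof}
We choose $\kappa$ in Step 4. Suppose that the conclusion fails for some $\ep$ and $t_*$. The double exponential bound controls the gradient on $[0,t_*]$. So there is $B\ge1$ such that all smooth data in $\cU$ within $C^k$ distance $\ep$ of $g$ satisfy
\begin{equation}\label{hyp}
\nrm{\nabla\omega(t)}_{L^\infty}\le\kappa t+B\qquad\text{for all }t\ge0 .
\end{equation}
Let $T\ge B$ be a large integer, and put
\[
N=T^{29},\qquad a=N^{-k-1}.
\]
All constants below are independent of $T$.

\smallskip\noindent\textbf{Step 1. A large family of data.}
Choose $-r<b<b'<r$ so that $[-2r,2r]\times[b,b']$ contains no critical point of $g$. Let $\chi\in C_c^\infty(-2r,2r)$ satisfy $|\chi|\le1$ and $\chi=1$ on $[-r,r]$. Let $\varphi\in C_c^\infty(0,1)$ have integral zero, with $|\varphi|\le1$ and $\varphi(\frac12)=1$. For $\nu\in\{0,1\}^N$, define
\[
\omega_0^\nu=g+a\,\chi(y_1)\sum_{j=0}^{N-1}\nu_j\,\varphi\Big(N\frac{y_2-b}{b'-b}-j\Big).
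\]
These functions have mean zero, and $\nrm{\omega_0^\nu-g}_{C^k}\le C/N$. For large $T$ they lie in $\cU$ and satisfy \eqref{hyp}.

They coincide with $g$ near its critical points, and for large $T$ they have no others. Let $n$ be the number of these points, and $Z$ the set of critical values. We claim that
\begin{equation}\label{EP}
|E_P(\omega_0^\nu)|\le Ce^{-c_1P}\qquad\text{for all }P\ge1,
\end{equation}
where $C,c_1>0$ depend only on $g$ and the fixed coordinates.

Indeed, consider a level set $\{\omega_0^\nu=c\}$ with $c\notin Z$. Away from the critical points, it has bounded length and the gradient is bounded below, so this part contributes $O(1)$ to $\cL$. A Morse chart around an extremum also contributes $O(1)$. In a chart around a saddle, an explicit computation for $z_1z_2$ gives a logarithm. Altogether,
\[
\cL(\{\omega_0^\nu=c\})\le C\Big(1+\log_+\frac1{\operatorname{dist}(c,Z)}\Big).
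\]
Hence $\operatorname{dist}(\omega_0^\nu,Z)\le Ce^{-P/C}$ on $E_P(\omega_0^\nu)$, and the coarea formula gives \eqref{EP}.

\smallskip\noindent\textbf{Step 2. Two of the velocities almost agree.}
Choose a set of at most $CT^{28}$ nodes in $[0,T]\times\TT^2$ such that every point is within $T^{-9}$ of a node. The velocities $u^\nu$ take values in a fixed disc, which we cut into at most $CT^6a^{-2}$ cells of diameter at most $aT^{-3}$. For each $\nu$, record the cell containing $u^\nu$ at each node. The number of possible records is at most
\[
(CT^6a^{-2})^{CT^{28}}\le\exp(CT^{28}\log T)<2^N
\]
for large $T$. So two different members of the family have the same record. Call the two solutions $\omega$ and $\omega'$, and put
\[
w=\omega'-\omega,\qquad U=u'-u,\qquad m=\sup_{0\le t\le T}\nrm{w(t)}_{L^\infty}.
\]
Then $|U|\le aT^{-3}$ at every node.

On $[0,T]$, the Biot--Savart law gives $\nrm{U(t)}_{C^{1/2}}+\nrm{U(t)}_{H^1}\le Cm$. With $\mathbb P$ the Leray projection,
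\[
\partial_tU=-\mathbb P(U\cdot\nabla u+u'\cdot\nabla U).
\]
Since $\nrm{\nabla u}_{L^2}+\nrm{u'}_{L^\infty}\le CM$, we get $\nrm{\partial_tU}_{L^2}\le Cm$. The inequality $\nrm{h}_{L^\infty}\le C\nrm h_{L^2}^{1/3}\nrm h_{C^{1/2}}^{2/3}$ then shows that
\[
|U(t,x)-U(s,x')|\le Cm\big(|t-s|^{1/3}+|x-x'|^{1/2}\big).
\]
Comparing each point with a nearby node, we obtain
\begin{equation}\label{Usmall}
\nrm{U}_{L^\infty([0,T]\times\TT^2)}\le C(a+m)\,T^{-3}.
\end{equation}

\smallskip\noindent\textbf{Step 3. The difference is almost passive.}
We have $(\partial_t+u\cdot\nabla)w=-U\cdot\nabla\omega'$. By \eqref{hyp}, $\nrm{\nabla\omega'}_{L^\infty}\le2T$ on $[0,T]$. So by \eqref{Usmall}, $w$ changes by at most $C(a+m)/T$ along any trajectory of $u$ during $[0,T]$. Since $\nrm{w(0)}_{L^\infty}\le a$, this gives $m\le2a$ for large $T$. Consequently,
\begin{equation}\label{passive}
w\text{ changes by at most }a/4\text{ along every trajectory of }u\text{ during }[0,T].
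\end{equation}

\smallskip\noindent\textbf{Step 4. Too much fluid leaves the box.}
We work in the moving frame of $\omega$, with $G(t)=C_*(\kappa t+B)$. Set
\[
K=\frac{29(k+1)+1}{c_1},\qquad P=K\log T,\qquad\kappa=\min\Big\{1,\frac{c_0}{2C_*(3n+4)K}\Big\}.
\]
Note that $\kappa$ does not depend on $\ep$, $t_*$ or $B$. For large $T$,
\[
\Lambda(T)=\frac{c_0}{C_*\kappa}\log\Big(1+\frac{\kappa T}B\Big)\ge(3n+4)P .
\]
Let $I\subset(0,T)$ be the interval given by Proposition~\ref{window}. By \eqref{EP} and the choice of $K$,
\begin{equation}\label{upper}
|\{y\in D:\tau_0(y)\in I\}|\le Ce^{-c_1P}=\frac{Ca}T .
\end{equation}

The two initial data differ in some digit $\nu_j$. So there is $b''\in(b,b')$ such that $w(0)$ is constant, equal to $a$ or $-a$, on $[-r,r]\times\{b''\}$. Also, $w(0)=0$ on $[-r,r]\times\{b\}$. Apply Lemma~\ref{fluxlemma} to $Q=[-r,r]\times[b,b'']$ and to $w$, written in the moving frame. By \eqref{hyp}, $w(t)$ has Lipschitz constant at most $2G(t)$. By \eqref{passive}, its values on particles from the top and the bottom of $Q$ differ by at least $a/2$ up to time $T$. Hence
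\[
|\{y\in Q:\tau_0(y)\in I\}|\ge\frac a2\int_I\frac{c_0}{2G}\,dt=\frac{aP}4 .
\]
For large $T$ this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For each integer $j\geq 1$, let
\[
\mathcal O_j=\{\omega_0\in\cU\cap C^\infty:\ \nrm{\nabla\omega(t)}_{L^\infty}>j\gamma(t)\ \text{ for some }t>j\}.
\]
This set is open, by lower semicontinuity. Every nonempty open subset of $\cU\cap C^\infty$ contains all smooth mean-zero functions in some $C^k$ ball, $k\ge2$, around a Morse function $g$. Choose $t_*>j$ so that $j\gamma(t)\le\kappa(g,k)\,t$ for $t\ge t_*$. Proposition~\ref{count} shows that the ball meets $\mathcal O_j$. Thus each $\mathcal O_j$ is dense, and $\bigcap_j\mathcal O_j$ is the required residual set.
\end{proof}

\subsection{Smooth perturbations of $\alpha\cos x_1+\beta\cos x_2$}

\begin{proof}[Proof of Proposition~\ref{prop_cos}]
Fix $k\ge1$, and let $\chi,\varphi$ be as in the proof of Proposition~\ref{count}. For small $a>0$, put
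\[
\ell=a^{\frac1{2k}},\qquad d=a^{1+\frac1{4k}},\qquad T=(\log a)^2,\qquad\tilde\omega_0=\omega^*+a\chi(y_1)\varphi(y_2/\ell).
\]
Then $\nrm{\tilde\omega_0-\omega^*}_{C^k}\le Ca^{1/2}$. Let $\omega_0\in C^1_0$ satisfy $\nrm{\omega_0-\tilde\omega_0}_{L^\infty}\le d$. Then $\nrm{\omega_0-\omega^*}_{L^2}\le Cd$, and $\omega_0\in\cU$ for small $a$.

Let $\Pi$ be the projection onto the Fourier modes with $|\xi|=1$. By conservation of enstrophy and energy, $\sum_{\xi\neq0}(1-|\xi|^{-2})|\hat\omega(t,\xi)|^2$ is constant. Hence $\nrm{(1-\Pi)\omega(t)}_{L^2}\le Cd$. Every function in the range of $\Pi$ is a steady state, so \eqref{quad} gives $|\frac d{dt}\hat\omega(t,\xi)|\le C_\xi d$ for each $\xi$. Therefore $|\dot p|\le Cd$ and $\nrm{\rho(t)-\omega^*}_{L^2}\le Cd(1+t)$. Interpolate with the $L^\infty$ bound, and use the embedding $W^{1,q}\subset L^\infty$ with $q>2$ close to $2$. For small $a$ we obtain
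\begin{equation}\label{vclose}
\nrm{v-u^*}_{L^\infty}\le a^{1+\frac1{8k}}\qquad\text{on }[0,T].
\end{equation}

Let $c^*$ be the value of $\omega^*$ at the saddle point $y=0$. We claim that
\begin{equation}\label{claim}
y\in D,\quad\tau_0(y)\ge T\quad\Longrightarrow\quad|\omega^*(y)-c^*|<a/4 .
\end{equation}
Suppose not. Since $u^*\cdot\nabla\omega^*=0$, \eqref{vclose} shows that $|\omega^*-c^*|\ge a/8$ along the trajectory $y(t)$ for $t\le T$. As $\nabla\omega^*(0)=0$, this gives $|y(t)|^2\ge ca$. By \eqref{linear} and \eqref{vclose}, the function $W=y_1^2-y_2^2$ then satisfies
\[
\dot W\ge\lambda|y|^2\ge\lambda\max\{|W|,ca\}.
\]
Since $|W|\le r^2$ in $D$, this forces $T\le C|\log a|$, which is false for small $a$. The claim follows.

Let $Q=[-r,r]\times[0,\ell/2]$. Take points $y$ and $y'$ on its top and bottom sides, both with exit time at least $T$. By \eqref{claim},
\[
\omega_0(y)-\omega_0(y')\ge a-\tfrac a2-2d\ge\tfrac a4 .
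\]
Lemma~\ref{fluxlemma}, applied to $\rho$ with $I=(T,\infty)$, gives \eqref{super}.
\end{proof}

\section{Generic superlinear growth on the whole plane}\label{sec_plane}

We use the following result, which is \cite[Corollary 3.4]{JYZ} and rests on the stability theorem of \cite{AC}. There are constants $\delta,c_0>0$ and $r\in(0,\frac1{10})$ such that, for every $\omega_0\in C^1_c\cap\cX_{odd,+}$ satisfying \eqref{lambclass}, there is a $C^1$ function $p(t)$ with $|p(0)|<\frac1{10}$ and the following property. In the coordinates
\[
y=(x_1+1-t-p(t),\,x_2),
\]
the field that transports the vorticity satisfies \eqref{box} on $D=[-r,r]^2$ for all $t\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
At time $0$, the segment $J=D\cap\{y_2=0\}$ corresponds to a subset of $[-\frac65,-\frac45]\times\{0\}$. Since $\omega_0$ is odd and $\partial_2\omega_0>0$ there, $J$ is an arc of the level set $\{\omega_0=0\}$ without critical points. It joins $L_0$ to $R_0$, so it contains a point with $\tau_0=\infty$. At its endpoints, $\tau_0=0$. Lemma~\ref{lip}, with $G(t)=\nrm{\nabla\omega(t)}_{L^\infty}$, gives
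\[
\Lambda(\infty)\le\cL(J)\le\int_{-6/5}^{-4/5}\frac{dx_1}{\partial_2\omega_0(x_1,0)} .
\]
This is the stated bound.

Positivity of $\partial_2\omega_0$ on the segment is an open condition in $C^1$. For density, note that every smooth $\omega_0\in\cX_{odd,+}$ has $\partial_2\omega_0\ge0$ on the axis. Let $\zeta\in C_c^\infty$ be nonnegative, even in $x_2$ and positive on the segment, with $|\operatorname{supp}\zeta|<5-|\operatorname{supp}\omega_0|$. For all small $\ep>0$, the function $\omega_0+\ep x_2\zeta$ lies in $\cX_{odd,+}$, satisfies \eqref{lambclass}, and has positive $x_2$-derivative on the segment.
\end{proof}

\appendix
\section{The flux argument}\label{app}

We keep the setting of Section~\ref{sec_exit}. The idea of the following lemma is due to Denisov \cite{Den}; see also \cite[Lemma A.1]{JYZ}. We need a version for functions that are only approximately transported.

\begin{lemma}\label{fluxlemma}
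Let $Q\subset D$ be a homeomorphic image of a closed square, with its left side in $L_s$ and its right side in $R_s$. Let $t_1<\infty$ be the maximum of $\tau_s$ on the right side, and let $I\subset(t_1,\infty)$ be an interval.

For $t\in I$, let $\theta(t,\cdot)$ be a function on $D$ with Lipschitz constant at most $H(t)$, where $H$ is continuous and positive. Suppose that, for some $\mu>0$ and all $t\in I$,
\[
|\theta(t,X(t,s,y))-\theta(t,X(t,s,y'))|\ge\mu
\]
whenever $y$ is on the top side of $Q$, $y'$ is on its bottom side, and $\tau_s(y)=\tau_s(y')=t$. Then
\[
|\{y\in Q:\tau_s(y)\in I\}|\ge\mu\int_I\frac{c_0}{H(t)}\,dt .
\]
\end{lemma}

\begin{proof}
Fix $t\in I$, and consider the compact set $F_t=\{y\in Q\cap R_s:\tau_s(y)=t\}$. A path in $Q$ from the right side to the left side starts in $R_s$ with $\tau_s<t$. It stays in $R_s$ as long as $\tau_s\le t$, and it ends in $L_s$. So it meets $F_t$.

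A closed subset of a square that meets every path from the right side to the left side contains a continuum joining the top and the bottom. Let $K_t\subset F_t$ be such a continuum. Its image $X(t,s,K_t)$ is a connected subset of the right side of $D$, hence a segment. On this segment $\theta(t,\cdot)$ takes two values that differ by at least $\mu$, so its length is at least $\mu/H(t)$.

Each particle of $Q$ has at most one first exit. The claim therefore follows from \eqref{flux}, applied to the set of times and places at which the particles of $\bigcup_{t\in I}F_t$ exit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} K.~Abe and K.~Choi, \emph{Stability of Lamb dipoles}, Arch. Ration. Mech. Anal. 244 (2022), 877--917.

\bibitem{AS} T.~Alazard and A.~R.~Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem{CS} S.~Chen and Y.~Sun, \emph{Remarks on linear growth of vorticity gradients and support diameters for 2D Euler flow in half-plane}, arXiv:2605.31541.

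\bibitem{CZ} X.~Chen and Z.~Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem{CJ} K.~Choi and I.-J.~Jeong, \emph{Infinite growth in vorticity gradient of compactly supported planar vorticity near Lamb dipole}, Nonlinear Anal. Real World Appl. 65 (2022), 103470.

\bibitem{Den} S.~A.~Denisov, \emph{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. 23 (2009), 755--764.

\bibitem{DE} T.~D.~Drivas and T.~M.~Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. 10 (2023), 1--100.

\bibitem{FT} C.~Foias and R.~Temam, \emph{Determination of the solutions of the Navier--Stokes equations by a set of nodal values}, Math. Comp. 43 (1984), 117--133.

\bibitem{JYZ} I.-J.~Jeong, Y.~Yao and T.~Zhou, \emph{Superlinear gradient growth for 2D Euler equation without boundary}, arXiv:2507.15739.

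\bibitem{KS} A.~Kiselev and V.~\v{S}ver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014), 1205--1220.

\bibitem{Koch} H.~Koch, \emph{Transport and instability for perfect fluids}, Math. Ann. 323 (2002), 491--523.

\bibitem{MB} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{MSY} A.~Morgulis, A.~Shnirelman and V.~Yudovich, \emph{Loss of smoothness and inherent instability of 2D inviscid fluid flows}, Comm. Partial Differential Equations 33 (2008), 943--968.

\bibitem{WZ} G.~Wang and B.~Zuo, \emph{Nonlinear stability of sinusoidal Euler flows on a flat two-torus}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{Yud} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

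\bibitem{Z} A.~Zlato\v{s}, \emph{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. 268 (2015), 396--403.

\end{thebibliography}

\end{document}
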